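# A resolution of Carlsson's conjecture on the K-theory of fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlsson conjectured that the $p$-complete K-theory spectrum of a field $F$ containing an algebraically closed field is a derived completion of the K-theory of representations of its absolute Galois group $G_F$. We prove that the conjecture holds if and only if the Sylow $p$-subgroups of $G_F$ are abelian. In every other case, for instance $F=\mathbb C(t)$, the comparison map has infinite kernel in every positive degree. We also prove a corrected statement for all such $F$: with finite coefficients, the map is surjective and its kernel is exactly the Bott-power torsion.

## 1. Introduction

Fix a prime $p$ and a separably closed field $k$ of characteristic different from $p$. Write $X_p$ for the $p$-completion of a spectrum $X$. For a profinite group $G$, let $\operatorname{Rep}G$ be the category of continuous finite-dimensional representations over the discrete field $k$. Let $K(\operatorname{Rep}G)^\wedge$ be the derived completion [C1] along the map $K(\operatorname{Rep}G)\to\mathbb F_p$ given by dimension mod $p$.

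For a field $F\supseteq k$, the functor $W\mapsto (F^{s}\otimes_kW)^{G_F}$ induces the *representational assembly map*
$$\alpha_F:K(\operatorname{Rep}G_F)^\wedge\longrightarrow K(F)_p .$$

**Carlsson's conjecture** [C2, C3]. *The map $\alpha_F$ is an equivalence.*

### Previous work

Carlsson proved the conjecture when $G_F$ is abelian and topologically finitely generated [C2]. He remarked there that he had no counterexample, but suspected that non-abelian groups would require completing Green functors instead of rings. Barwick [B] developed foundations for that version. Carlsson also proposed that the derived completion of the representation ring computes $p$-completed Milnor K-theory. Lyo [Ly] verified a twisted variant for certain local fields, and Lawson [La] studied the completion for nilpotent groups.

For pro-$p$ groups, the motivic Atiyah–Segal theorem of [C3, C4] reduces the conjecture to a rigidity statement. The preprint [CJ] announces that statement. We return to it below.

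### Results

Let $T(F)$ be the fibre of $\alpha_F$.

**Theorem A.** *Let $F\supseteq k$ be any field. Then $K(\operatorname{Rep}G_F)^\wedge\simeq K(F)_p\oplus T(F)$, and:*

1. *If the Sylow $p$-subgroups of $G_F$ are abelian, then $T(F)=0$.*
2. *Otherwise $\pi_n(T(F))/p$ is infinite for every $n\ge1$.*

Case 2 includes the function field of every variety of positive dimension. For $F=\mathbb C(t)$ the two sides of the conjecture are not even abstractly equivalent, since $\pi_2K(F)_p=\mathbb Z_p$.

Let $\beta\in\pi_2K(k)_p$ be the Bott element.

**Theorem B.** *For every field $F\supseteq k$, the map $\alpha_F$ is a $K(1)$-local equivalence. For every $r\geq 1$ it induces an isomorphism*
$$\pi_*\big(K(\operatorname{Rep}G_F)^\wedge/p^r\big)\big/(\beta\text{-power torsion})\;\cong\;K_*(F;\mathbb Z/p^r).$$

**Theorem C.** *The Green functor completion agrees levelwise with the ordinary one. Hence the Green functor version of the conjecture holds for exactly the fields in Theorem A(1). The proposed description of Milnor K-theory is false for $\mathbb C(t)$.*

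Theorem A conflicts with [CJ]. The rigidity statement announced there, combined with the completion theorem of [C4], would give the conjecture for all pro-$p$ Galois groups. So those two statements cannot both hold as stated. Our proofs use neither. We do not decide whether some other functor of $G_F$ recovers the connective spectrum $K(F)_p$ for all $F$.

### The obstruction

Suppose $G$ is free pro-$p$ of rank two, and let $\rho$ be a $p$-dimensional irreducible representation of a Heisenberg quotient of order $p^3$. Fix a maximal subgroup $M$. In $R(G)/p$, let $\mathfrak a$ be the ideal of classes induced from $M$. Let $\mathfrak b$ be generated by the classes induced from the other maximal subgroups and by all $\chi-1$, with $\chi$ one-dimensional. Then $\mathfrak a+\mathfrak b$ is the augmentation ideal.

Count mod $p$ the constituents of the form $\rho\otimes\chi$. This count vanishes on $\mathfrak a\mathfrak b$. But $\rho$ is induced from every maximal subgroup, so $\rho-\operatorname{Ind}_M^G1$ lies in $\mathfrak a\cap\mathfrak b$, and its count is $1$. The resulting nonzero element of $(\mathfrak a\cap\mathfrak b)/\mathfrak a\mathfrak b$ detects a class in $\pi_1$ of the completion that does not come from units of the field.

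The equality of two inductions used here is one of the Langlands–Deligne relations among monomial representations [D]. Our higher-degree invariant was suggested by the link between Heisenberg groups and symplectic buildings in [AL].

## 2. Conventions and quoted results

Tensor products of spectra and of their modules are derived. We write $H^*(G)=H^*(G,\mathbb F_p)$, and *character* means one-dimensional representation. We fix compatible $p$-power roots of unity in $k$, with $\zeta$ of order $p$. Each $x\in F^\times$ then has a Kummer homomorphism $\phi_x:G_F\to\mathbb Z_p$, and $F^\times/p=H^1(G_F)$.

Put $\kappa=K(k)_p$. By Suslin [Su], $\pi_*\kappa=\mathbb Z_p[\beta]$, and $\kappa$ is unchanged when $k$ is enlarged. For a $\kappa$-module $M$ put $\overline M=M\otimes_\kappa\mathbb F_p=M/(p,\beta)$. Define
$$A(G)=K(\operatorname{Rep}G)\otimes_{K(k)}\kappa .$$
By dévissage this is the free $\kappa$-module on the simple representations. Thus $\overline{A(G)}$ is the discrete ring $\bar R(G)=K_0(\operatorname{Rep}G)/p$. Let $\mathfrak m_G\subset \bar R(G)$ be its augmentation ideal.

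For a map $A\to\mathbb F_p$ from a connective commutative ring spectrum, the completion of an $A$-module $M$ is
$$M^\wedge=\operatorname{Tot}\big(\mathbb F_p^{\otimes_A(\bullet+1)}\otimes_AM\big).$$
Completion is exact and lax symmetric monoidal, and its values are $p$-complete. We write $\hat A(G)=A(G)^\wedge$. This equals $K(\operatorname{Rep}G)^\wedge$, because $K(\operatorname{Rep}G)\to A(G)$ is an equivalence mod $p$.

We use the following results.

**(Q1)** [C1]. A map that becomes an equivalence after $\mathbb F_p\otimes_A-$ induces an equivalence on completions. If $M$ is bounded below and each $\pi_i(M/p)$ is killed by a power of $\ker(\pi_0A\to\mathbb F_p)$, then $M^\wedge=M_p$.

**(Q2)** The norm residue theorem gives $K^M_*(F)/p\cong H^*(G_F)$. For $F\supseteq k$, the mod $p$ motivic spectral sequence therefore has $E_2$-term $(K^M_*(F)/p)[\beta]$, and it degenerates by multiplicativity [V], [W, VI.4]. So $K(F)_p$ is the $p$-completed free $\kappa$-module on any set of symbols forming a basis of $K_*^M(F)/p$.

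**(Q3)** The virtual representations of dimension zero of a finite group $H$ are spanned by the elements $\operatorname{Ind}_S^H(\chi-1)$, where $\chi$ is a character of a subgroup $S$. In characteristic zero this is [D, 1.5]. In positive characteristic it follows from the surjectivity of the decomposition map [Se, §16.1].

**(Q4)** If $C_p$ acts on a $\mathbb Z[1/p]$-linear idempotent-complete stable $\infty$-category $\mathcal D$, then $L_{K(1)}K(\mathcal D^{hC_p})\simeq (L_{K(1)}K(\mathcal D))^{hC_p}$ [CMNN, Theorem C]. In $K(1)$-local spectra, homotopy fixed points for a finite group agree with homotopy orbits [HoS].

From (Q1) we obtain a recognition principle.

**(R)** Let $C$ be a connective commutative $A(G)$-algebra. If $\mathfrak m_G$ kills $\pi_0(C)/p$ and $\mathbb F_p\to\mathbb F_p\otimes_{A(G)}C$ is an equivalence, then $\hat A(G)\simeq C_p$.

## 3. The structure of the completion

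Call $G$ *admissible* if $\operatorname{Hom}(U,k^\times)$ is $p$-divisible for every open subgroup $U$. For pro-$p$ groups this is the total torsion freeness of [C3]. Kummer theory shows that $G_F$ is admissible for $F\supseteq k$. Products of copies of $\mathbb Z_p$ are admissible. So are closed subgroups of admissible groups, since a character of a closed subgroup extends to an open subgroup.

**Lemma 3.1.** *If $G$ is admissible and $H\subseteq G$ is closed, then*
$$\mathfrak m_H=\mathfrak m_G\bar R(H)=\mathfrak m_G^2\bar R(H).$$
*In particular $\mathfrak m_G=\mathfrak m_G^2$.*

*Proof.* By (Q3) and the projection formula, it suffices to show that $\chi-1\in\mathfrak m_G^2\bar R(S)$ for each character $\chi$ of a closed subgroup $S$. After extending $\chi$, we may assume $S$ is open, of index $d$.

Choose a power $q\ge 2d$ of $p$ and a character $\psi$ of $S$ with $\psi^q=\chi$. Put $W=\operatorname{Ind}_S^G\psi$. Since $\psi$ is a summand of $W|_S$,
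$$\sum_{i=0}^d(-1)^i[\Lambda^iW]\,\psi^{d-i}=0\quad\text{in }\bar R(S).$$
Modulo $\mathfrak m_G$ we have $[\Lambda^iW]\equiv\binom di$, so $(\psi-1)^d\in\mathfrak m_G\bar R(S)$. Therefore $\chi-1=(\psi-1)^q\in\mathfrak m_G^2\bar R(S)$. ∎

Part (a) of the next proposition adapts an argument of Hebestreit and Scholze [HS] about idempotent ideals.

**Proposition 3.2.** *Let $G$ be admissible, and put $A=A(G)$ and $\hat A=\hat A(G)$.*

(a) *The ring $\hat A$ is connective, $\pi_0\hat A=\mathbb Z_p$, and $\mathbb F_p\otimes_A\hat A=\mathbb F_p$. For bounded below $M$ we have $M^\wedge=(\hat A\otimes_AM)_p$.*

(b) *For closed $H\subseteq G$, the completion of $A(H)$ as an $A$-module is $\hat A(H)$.*

(c) *If $G$ is a cofiltered limit of admissible groups $G_i$, then $\hat A/p=\operatorname{colim}\hat A(G_i)/p$.*

*Proof.* (a) Let $I$ be the fibre of $A\to\kappa$, and let $A_n$ be the cofibre of $I^{\otimes_An}\to A$. The fibre of $A_{n+1}\to A_n$ is $Q_n=\kappa\otimes_AI^{\otimes_A n}$. We have
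$$\overline{Q_n}=\mathbb F_p\otimes_AI^{\otimes_An}=\big(\mathbb F_p\otimes^{L}_{\bar R(G)}\mathfrak m_G\big)^{\otimes_{\mathbb F_p} n}.$$
This is $n$-connective because $\mathfrak m_G=\mathfrak m_G^2$. Since $Q_n$ is bounded below and $\beta$ has positive degree, $Q_n/p$ is also $n$-connective.

Put $A_\infty=\lim (A_n)_p$. For bounded below $M$, each homotopy group of $(A_\infty\otimes_AM)/p$ agrees with that of $(A_n\otimes_AM)/p$ for large $n$. It is therefore killed by a power of the augmentation ideal. The same connectivity estimates give $\mathbb F_p\otimes_AA_\infty=\mathbb F_p$.

By (Q1), $M^\wedge=(A_\infty\otimes_AM)_p$, and in particular $\hat A=A_\infty$. The fibre of $A_\infty\to A_1=\kappa$ is $p$-complete and $1$-connective mod $p$, hence $1$-connective.

(b) Apply (R) to the $A(H)$-algebra $\hat A\otimes_AA(H)$, using (a) and Lemma 3.1.

(c) Apply (R) to $\operatorname{colim}\hat A(G_i)$. ∎

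By (b), induction from an open subgroup $U$ gives a map $\operatorname{Ind}:\hat A(U)\to\hat A(G)$. The composite $\operatorname{Ind}\circ\operatorname{Res}$ is multiplication by $[G:U]\in\pi_0\hat A(G)$. If $G=G_F$ and $U=G_E$, then
$$\alpha_F\circ\operatorname{Ind}=N_{E/F}\circ\alpha_E.\tag{1}$$
Indeed, $(F^s\otimes\operatorname{Ind}W)^G\cong(F^s\otimes W)^U$ as $\operatorname{Rep}G$-linear functors of $W$.

## 4. The splitting and the abelian case

We first recall Carlsson's computation for $\mathbb Z_p$ [C2]. Let $\mathbb Z/p^r$ act by scaling on the line with coordinate $s^{1/p^r}$. Localization, dévissage and homotopy invariance give cofibre sequences
$$A(\mathbb Z/p^r)\to A(\mathbb Z/p^r)\to K(k[s^{\pm1}])\otimes_{K(k)}\kappa .$$
On the left, passing from $r$ to $r+1$ multiplies the generator by the class of $k[s^{1/p^{r+1}}]/(s^{1/p^r})$, which has dimension $p$. So $\mathbb F_p\otimes_{A(\mathbb Z_p)}-$ kills the colimit of the left-hand terms. Taking tensor products over $\kappa$ and applying (R), we obtain for any set $J$
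$$\hat A(\mathbb Z_p^J)\simeq K\big(k[s_j^{\pm1}:j\in J]\big)_p.\tag{2}$$
This is the $p$-completed free $\kappa$-module on the square-free monomials in the classes $\{s_j\}$.

For $\phi:G\to\mathbb Z_p$ define $[\phi]=\phi^*\{s\}\in\pi_1\hat A(G)$. The case $|J|=2$ of (2) shows that $[\phi+\phi']=[\phi]+[\phi']$. Naturality of descent along $s\mapsto x$ gives $\alpha_F[\phi_x]=\{x\}$.

The ring map $\alpha_F$ thus hits every symbol. By (Q2) it has a $\kappa$-linear section, which proves the splitting in Theorem A. In particular $\pi_*(T(F)/p)=\ker\pi_*(\alpha_F/p)$.

**Lemma 4.1.** *Let $F_P$ be the fixed field of a Sylow $p$-subgroup $P\subseteq G_F$. Then $\pi_*(T(F)/p)\to\pi_*(T(F_P)/p)$ is injective.*

*Proof.* Every open $U\supseteq P$ has index prime to $p$, so restriction from $G_F$ to $U$ is injective on $\pi_*(\hat A/p)$. Pass to the colimit using Proposition 3.2(c). ∎

*Proof of Theorem A(1).* By Lemma 4.1 we may assume that $G_F$ is abelian and pro-$p$. Choose elements $x_j\in F^\times$, $j\in J$, forming a basis of $F^\times/p$. The map $(\phi_{x_j}):G_F\to\mathbb Z_p^J$ is an isomorphism on Frattini quotients, so it is surjective. It splits because the target is a projective abelian pro-$p$ group. Hence it is an isomorphism.

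Now $K^M_*(F)/p=H^*(G_F)$ is exterior on the $x_j$. By (2) and (Q2), $\alpha_F$ takes a basis to a basis. ∎

## 5. The Heisenberg invariant

### A differential graded algebra

Let $H$ be an admissible pro-$p$ group. Let $\mathcal V$ consist of the lines in $H^1(H)$ together with an extra symbol $0$. Define ideals of $\bar R(H)$ by
$$\mathfrak a_v=\operatorname{Ind}_{\ker v}^H\bar R(\ker v)\quad(v\text{ a line}),\qquad \mathfrak a_0=(\chi-1:\chi\text{ a character of }H).$$
Every irreducible representation of dimension greater than one is induced from a maximal subgroup. Hence $\sum_v\mathfrak a_v=\mathfrak m_H$.

Take the exterior algebra over $\bar R(H)$ on generators $e_v$ of degree one, for $v\in\mathcal V$, with differential $de_v=1$. Let
$$\mathcal C(H)=\bigoplus_{\{v_1,\dots,v_j\}\subseteq\mathcal V}\mathfrak a_{v_1}\cdots\mathfrak a_{v_j}\;e_{v_1}\cdots e_{v_j},$$
with $\bar R(H)$ in degree zero. This is a commutative dg subalgebra with $H_0=\mathbb F_p$. For $0\ne a\in H^1(H)$ we write $e_a$ for the generator indexed by the line through $a$.

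The homology of $\mathcal C(H)$ is killed by $\mathfrak m_H$, so $\mathcal C(H)$ is complete by (Q1). Completing $A(H)\to\bar R(H)\to\mathcal C(H)$ gives ring maps
$$c_H:\hat A(H)\to\overline{\hat A(H)}=\bar R(H)^\wedge\to\mathcal C(H).$$

**Lemma 5.1.** (a) *We have $c_H[\phi]=0$ for every $\phi:H\to\mathbb Z_p$.*

(b) *Suppose $H$ is closed and $U$ is open in an admissible group $G$. For $gU\in(G/U)^H$, define $j_g:H\to U$ by $j_g(x)=g^{-1}xg$. Then for $y\in\pi_*\hat A(U)$,*
$$c_H\big(\operatorname{Res}_H\operatorname{Ind}_U^Gy\big)=\sum_{gU\in(G/U)^H}c_H(j_g^*y).$$

*Proof.* (a) The map $\bar R(\mathbb Z_p)\to\mathcal C(H)$ factors through the complex $[\mathfrak m_{\mathbb Z_p}\to\bar R(\mathbb Z_p)]\simeq\mathbb F_p$, using $x\mapsto\phi^*(x)e_0$ in degree one. Its completion therefore factors through $\mathbb F_p$.

(b) A proper open subgroup $S\subset H$ lies in some $\ker v$. The map $\operatorname{Ind}_S^H:\bar R(S)\to\mathcal C(H)$ then has the $\bar R(H)$-linear null-homotopy $x\mapsto\operatorname{Ind}_S^H(x)e_v$. By Mackey's formula, $\operatorname{Res}_H\operatorname{Ind}_U^G$ and $\sum j_g^*$ are homotopic as $\bar R(G)$-linear maps $\bar R(U)\to\mathcal C(H)$. Complete over $A(G)$ and use Proposition 3.2(b). ∎

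### The classes

Let $U$ be a profinite group, and let $a,b\in H^1(U)$ be linearly independent with $a\cup b=0$. Then $(a,b)$ lifts to a surjection from $U$ onto the group of unipotent upper triangular $3\times3$ matrices over $\mathbb F_p$. This gives an irreducible representation $\rho$ of dimension $p$ with
$$\rho([x,y])=\zeta^{a(x)b(y)-a(y)b(x)}.$$
It is induced from a character $\theta_a$ of $\ker a$, and also from a character $\theta_b$ of $\ker b$.

Put $r_a=\operatorname{Ind}_{\ker a}^U1$ and $r_b=\operatorname{Ind}_{\ker b}^U1$. Each is a sum of $p$ characters. When $U$ is an admissible pro-$p$ group, we obtain a cycle
$$z(a,b)=(\rho-r_a)e_a-(\rho-r_b)e_b+(r_a-r_b)e_0\in\mathcal C(U)_1 .$$
It depends on the choice of $\rho$, but everything below holds for any choice.

**Lemma 5.2.** *Let $U=G_E$ for a field $E\supseteq k$, and let $a,b,\rho$ be as above. There is a class $h(a,b)\in\ker\pi_1(\alpha_E)$ with the following property. Let $j:H\to U$ be any homomorphism from an admissible pro-$p$ group such that $j^*a,j^*b$ are independent. Then*
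$$c_H\big(j^*h(a,b)\big)=[z(j^*a,j^*b)],$$
*where the cycle is formed with $j^*\rho$.*

*Proof.* Lemma 3.1 gives $\theta_a-1\in\mathfrak m_U\bar R(\ker a)$, and likewise for $b$. Also, $\chi-1=(\psi-1)^p$ whenever $\psi^p=\chi$. So we can write finite sums
$$\rho-r_a=\sum_{i\in J_a}u_iw_i,\qquad -(\rho-r_b)=\sum_{i\in J_b}u_iw_i,\qquad r_a-r_b=\sum_{i\in J_0}u_iw_i$$
with all $u_i\in\mathfrak m_U$. Here $w_i$ is induced from $\ker a$ for $i\in J_a$, is induced from $\ker b$ for $i\in J_b$, and has the form $\psi-1$ for $i\in J_0$.

Let $J$ be the disjoint union of the three index sets. Let $D$ be the complex $\bar R(U)^J\xrightarrow{(w_i)}\bar R(U)$ in degrees $1$ and $0$. The three sums add to zero, so $u=(u_i)$ is a $1$-cycle of $D$. Each $w_i$ vanishes in $\pi_0\bar R(U)^\wedge=\mathbb F_p$, so the unit extends to a module map $D\to\bar R(U)^\wedge$. Let $\bar h$ be the image of $u$.

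Given $j$, the composite $D\to\bar R(U)^\wedge\to\mathcal C(H)$ extends the unit. A second extension sends the $i$-th generator to $j^*(w_i)$ times $e_{j^*a}$, $e_{j^*b}$ or $e_0$, according to the index set containing $i$. The second extension sends $u$ to $z(j^*a,j^*b)$.

The two extensions differ by a map factoring through $\Sigma\bar R(U)^J$. Their values on $u$ therefore differ by an element of $\sum_i u_iH_1(\mathcal C(H))=0$. So $\bar h$ has the required image for every $j$.

Since $\hat A(U)$ is connective with torsion-free $\pi_0$, the class $\bar h$ lifts to some $\tilde h\in\pi_1\hat A(U)$. By (Q2) and the surjectivity of $\alpha_E$, we can write $\alpha_E(\tilde h)=\{x\}+p\,\alpha_E(y)$ with $x\in E^\times$ and $y\in\pi_1\hat A(U)$. Put
$$h(a,b)=\tilde h-[\phi_x]-py.$$
By Lemma 5.1(a), this correction does not change the image in $\mathcal C(H)$. ∎

### Detecting products

A *frame of length $n$* for $H$ is a linearly independent sequence $B=(a_1,b_1,\dots,a_n,b_n)$ in $H^1(H)$ with $a_i\cup b_i=0$ for all $i$. Put
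$$\omega_B=\sum_i a_i\wedge b_i\in\Lambda^2H^1(H),\qquad z_B=z(a_1,b_1)\cdots z(a_n,b_n).$$
We view $\omega_B$ as an alternating form on $H$. It has rank $2n$ and determines the span of $B$.

**Lemma 5.3.** *For each frame $B$ of length $n$ there is a homomorphism $\lambda_B:H_n(\mathcal C(H))\to\mathbb F_p$ such that, for every frame $B'$ of length $n$:*

1. *$\lambda_B(z_{B'})=0$ if $\omega_{B'}\ne\omega_B$;*
2. *$\lambda_B(z_{B'})=1$ if $\omega_{B'}=\omega_B$ and each entry of $B'$ is a scalar multiple of the corresponding entry of $B$.*

*Proof.* **A counting function.** For a representation $W$ of a closed subgroup containing $[H,H]$, let $W^\omega$ be the subspace on which every commutator $[x,y]$, with $x,y\in H$, acts by $\zeta^{\omega_B(x,y)}$.

Suppose $W$ is a representation of $H$, and choose $x_i,y_i\in H$ dual to $B$. The $x_i$ commute on $W^\omega$. The $y_i$ permute their joint eigenspaces through a free action of $(\mathbb Z/p)^n$. So $p^n$ divides $\dim W^\omega$, and we obtain an additive map
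$$\nu:\bar R(H)\to\mathbb F_p,\qquad \nu(W)=p^{-n}\dim W^\omega \bmod p.$$
It is invariant under twisting by characters, so $\nu(\mathfrak a_0)=0$.

Let $v_0,\dots,v_n$ be independent lines, and put $S=\bigcap\ker v_i$. By Mackey's formula, $\mathfrak a_{v_0}\cdots\mathfrak a_{v_n}$ consists of classes induced from $S$. Since $\omega_B$ is conjugation invariant, $\dim(\operatorname{Ind}_S^HW)^\omega=p^{n+1}\dim W^\omega$. Therefore
$$\nu(\mathfrak a_{v_0}\cdots\mathfrak a_{v_n})=0.\tag{3}$$

**A cocycle.** Give a line $v\subseteq\langle a_1,\dots,a_n\rangle$ the colour $\min\{i:v\subseteq\langle a_1,\dots,a_i\rangle\}$. Give all other elements of $\mathcal V$ the colour $0$. Sending $e_v$ to $f_{\mathrm{colour}(v)}$ defines a map of dg algebras
$$\Lambda_{\mathbb F_p}(e_v:v\in\mathcal V)\to\Lambda_{\mathbb F_p}(f_0,\dots,f_n),\qquad df_i=1.$$
For $e$ of degree $n$, let $\epsilon(e)$ be the coefficient of $f_1\cdots f_n$ in its image. Define $\lambda_B$ on $\mathcal C(H)_n$ by $\lambda_B(xe)=\nu(x)\epsilon(e)$ for monomials $e$.

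We check that $\lambda_B$ kills $d(x\,e_{v_0}\cdots e_{v_n})$, where $x\in\mathfrak a_{v_0}\cdots\mathfrak a_{v_n}$.

- If two of the $v_i$ have the same colour, then the monomial maps to zero, and so does its differential.
- If some $v_i$ is the symbol $0$, then $x\in\mathfrak a_0$ and $\nu(x)=0$.
- Otherwise the $v_i$ are lines of $n+1$ distinct colours. They are then independent, and $\nu(x)=0$ by (3).

So $\lambda_B$ descends to homology.

**Evaluation.** Write $B'=(a_1',b_1',\dots,a_n',b_n')$, with Heisenberg representations $\rho'_i$, and expand $z_{B'}$. Each coefficient is a linear combination of twists by characters of the representations $\bigotimes_{i\in I}\rho_i'$, for $I\subseteq\{1,\dots,n\}$. On such a representation, commutators act through the form $\sum_{i\in I}a_i'\wedge b_i'$, of rank $2|I|$. Hence $\nu$ takes the value $1$ on it if $|I|=n$ and $\omega_{B'}=\omega_B$, and the value $0$ otherwise. This proves the first assertion.

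In the second case, $a_i'$ has colour $i$ and every $b_i'$ has colour $0$. So only the term $\prod_i(\rho_i'-r_{a_i'})\,e_{a_1}\cdots e_{a_n}$ contributes, and it contributes $1$. ∎

## 6. Proof of Theorem A(2)

Let $G=G_F$ have a non-abelian Sylow $p$-subgroup $P$, with fixed field $F_P$. Fix $n,l\ge1$. We construct $l$ elements of $\pi_nT(F)$ whose images in $\pi_n\overline{\hat A(G)}$ are linearly independent. They will be transfers of products of Heisenberg classes.

### Step 1. A supply of frames

Since $P$ is admissible, $P^{\rm ab}$ is a product of copies of $\mathbb Z_p$. Hence $H^2(P^{\rm ab})=\Lambda^2H^1(P)$. By the five-term sequence, the kernel of $\Lambda^2H^1(P)\to H^2(P)$ is $H^1([P,P])^P$, which is nonzero.

By (Q2) in degree two, this kernel is spanned by the elements $t\wedge(1-t)$. So there is $t\in F_P$ such that $t$ and $1-t$ are independent in $F_P^\times/p$. The degree $d=[F(t):F]$ is prime to $p$.

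Let $q\ge pd$ be a large power of $p$, and choose $s$ with $s^q=t$. Put
$$E=F(s),\qquad U=G_E,\qquad L=F_P(s),\qquad H=G_L .$$
Then $P/H=\mu_q$ and $[G:U]=dq$. So $H$ is a Sylow $p$-subgroup of $U$.

Consider the map of $\mathbb F_p[\mu_q]$-modules
$$\mathbb F_p[\mu_q]\to L^\times/p,\qquad \xi\mapsto 1-\xi s.$$
The socle of the source is spanned by the norm element, which maps to $1-t$. This is nonzero, because the kernel of $F_P^\times/p\to L^\times/p$ is spanned by $t$. So the map is injective.

The classes $1-\xi s$ therefore span a $q$-dimensional subspace $Y\subseteq H^1(U)$ that injects into $H^1(H)$. All cup products of elements of $Y$ vanish, since they come from the field $k(s)$, which has $p$-cohomological dimension at most one.

### Step 2. A generic choice

Let $X=(G/U)^H$, so $|X|\le dq$. Put $\Gamma=N_G(H)/H=\operatorname{Aut}(L/F)$. Sylow's theorem in $U$ shows that $\Gamma$ acts transitively on $X$. Thus $X=\Gamma/\Gamma_0$, where $\Gamma_0=N_U(H)/H=\operatorname{Aut}(L/E)$ has order prime to $p$.

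For $g\in X$ and $v\in Y$ we have $j_g^*v=gv$ in $H^1(H)$. In particular $j_g^*$ is injective on $Y$.

Put $N=2nl$. For large $q$ there are $v_1,\dots,v_N\in Y$ such that:

- **(i)** whenever $g\in X$ and $gv_i=\sum_jc_jv_j$ in $H^1(H)$, we have $c_j=0$ for all $j\ne i$;
- **(ii)** no $v_i$ is fixed by the subgroup $\mu_p\subseteq\mu_q$.

To see this, choose the $v_i$ independently and uniformly. A given equation $gv_i=\sum c_jv_j$ with $c_j\neq0$ for some $j\ne i$ determines $v_j$ from the other vectors. So it holds with probability at most $p^{-q}$. Also $\dim Y^{\mu_p}=q/p$. The total probability of failure is thus at most
$$dq\,N p^{N-q}+Np^{q/p-q},$$
which tends to zero as $q$ grows.

Condition (i) with $g=1$ shows that the $v_i$ are independent. Divide them into $l$ frames $B_1,\dots,B_l$ of length $n$. For each such frame $B=(a_1,b_1,\dots,a_n,b_n)$ put
$$y_B=\operatorname{Ind}_U^G\big(h(a_1,b_1)\cdots h(a_n,b_n)\big).$$
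By (1), $y_B$ lies in $\ker\pi_n(\alpha_F)=\pi_nT(F)$.

### Step 3. Evaluation

Let $B,B'$ be among the chosen frames. Lemmas 5.1(b) and 5.2 give
$$\lambda_{B'}\,c_H(\operatorname{Res}_Hy_B)=\sum_{g\in X}\lambda_{B'}(z_{gB}).$$
By Lemma 5.3, a term vanishes unless $g\omega_B=\omega_{B'}$. In that case $g$ carries the span of $B$ onto that of $B'$. By (i), $g$ then multiplies each entry of $B$ by a scalar, and $B'=B$. So the term equals $1$.

Writing $\Gamma_B\subseteq\Gamma$ for the stabilizer of $\omega_B$, we obtain
$$\lambda_{B'}\,c_H(\operatorname{Res}_Hy_B)=\delta_{B,B'}\,[\Gamma_B:\Gamma_0]\quad\text{in }\mathbb F_p.\tag{4}$$

It remains to show that this index is prime to $p$. The Sylow $p$-subgroups of $\Gamma$ are conjugate to $P/H$, so they are cyclic of order $q$. It therefore suffices to show that $\Gamma_B$ has no element of order $p$.

Suppose $g$ is such an element. Then $g=\gamma^{q/p}$ for some $\gamma\in\Gamma$ of order $q$. The $\gamma$-orbit of $t$ has $p$-power length at most $d\le q/p$, so $g$ fixes $t$. Hence $g(s)=\xi s$ with $\xi\in\mu_p$. Moreover $\xi\ne1$, because $g\notin\Gamma_0$.

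On the other hand, $g$ multiplies each entry of $B$ by a scalar in $\mathbb F_p^\times$. As $g$ has order $p$, these scalars equal $1$. This contradicts (ii).

The functionals in (4) factor through $\pi_n\overline{\hat A(G)}$, so the images of $y_{B_1},\dots,y_{B_l}$ there are independent. Since $l$ was arbitrary, $\pi_n(T(F))/p$ is infinite. ∎

## 7. Proof of Theorem B

Write $\mathsf L$ for $K(1)$-localization. On $\kappa$-modules it is $M\mapsto M[\beta^{-1}]_p$. For $U=G_E$ we also write $T(U)$ for $T(E)$.

**Lemma 7.1.** *Let $U=G_E$ be a pro-$p$ group, with $E\supseteq k$, and let $a:U\to\mathbb Z_p$ be surjective. Put $V=a^{-1}(p\mathbb Z_p)$ and $a'=a/p:V\to\mathbb Z_p$. Let $M$ denote either $\mathsf L\hat A$ or $\mathsf LT/p$. Then $M(U)=M(V)^{hC_p}$. Moreover, every $y\in\pi_*M(U)$ with $y|_V=0$ has the form*
$$y=\operatorname{tr}([a']\,w),\qquad w\in\pi_*M(V),$$
*where $\operatorname{tr}:M(V)\to M(V)^{hC_p}$ is the transfer.*

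*Proof.* Apply (Q4) to the bounded derived category of $\operatorname{Rep}V$ to get $\mathsf LA(U)=(\mathsf LA(V))^{hC_p}$. These fixed points are $K(1)$-local homotopy orbits, so they commute with $K(1)$-local base change along $A(U)\to\hat A(U)$. Proposition 3.2(b) then gives descent for $\mathsf L\hat A$. Descent for the K-theory of fields also follows from (Q4). Hence it holds for $\mathsf LT/p$.

Let $C_p=\mathbb Z/p$ act by rotation on $S^1=\mathbb R/p\mathbb Z$. By (2) and Thomason's étale descent theorem [T], there is an equivariant equivalence of $\mathsf L\kappa$-algebras
$$\mathsf L\hat A(p\mathbb Z_p)=\mathsf LK(k[s^{\pm1/p}])\simeq(\mathsf L\kappa)^{h(p\mathbb Z)}=(\mathsf L\kappa)^{S^1}.$$
Here we use the Kummer cover $k[s^{\pm1/p^\infty}]$, whose $p$-complete K-theory is $\kappa$ with trivial action. The class $\{s^{1/p}\}$ generates the reduced cohomology of the circle, and it pulls back to $[a']$ on $V$.

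Thus $Z=M(V)$ is an equivariant module over $(\mathsf L\kappa)^{S^1}$. The action map $Z^{S^1}\to Z$ is an equivariant retraction of the inclusion of constant functions. Restricting functions to one free orbit in $S^1$, and taking homotopy fixed points, gives a fibre sequence
$$\Sigma^{-1}Z\to(Z^{S^1})^{hC_p}\to Z .$$
The first map takes a function supported on one of the $p$ open arcs and applies the transfer.

If $y|_V=0$, then the constant function $y$ comes from $\pi_*\Sigma^{-1}Z$. It is therefore the transfer of a class in $\pi_*Z$ multiplied by the generator of the reduced cohomology of $S^1$. Applying the retraction gives the formula. ∎

We now prove that $\mathsf LT(F)/p=0$. By Proposition 3.2(c), we may assume that $F$ has finite transcendence degree over $k$. We induct on that degree, for all $k$ simultaneously. In degree zero, $G_F$ is trivial and Theorem A(1) applies.

For the inductive step, Lemma 4.1 lets us assume that $G=G_F$ is pro-$p$. Choose $t\in F$ transcendental over $k$, and let $F_1$ be the separable closure of $k(t)$ inside $F$. The map $G\to G_{F_1}$ is surjective, and we call its kernel $\Phi$. The quotient $G/\Phi$ has cohomological dimension at most one, so it and its open subgroups are free pro-$p$ groups.

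The fixed field of $\Phi$ has smaller transcendence degree over the separably closed field $F_1^s$. Enlarging $k$ changes neither $\hat A$ nor $\alpha$. So $\mathsf LT(\Phi)/p=0$ by induction.

Put $M=\mathsf LT/p$. From now on, consider only open subgroups containing $\Phi$. By Proposition 3.2(c), every class in $\pi_*M(U)$ restricts to zero on some such subgroup of $U$.

**Claim.** *We have $[\phi]\,y=0$ for all $y\in\pi_*M(U)$ and all $\phi:U/\Phi\to\mathbb Z_p$.*

We induct on the least index of a subgroup on which $y$ vanishes. Index one is trivial. Otherwise, choose $V$ of index $p$ in $U$ containing that subgroup. By induction, $[\psi]\,y|_V=0$ for all $\psi:V/\Phi\to\mathbb Z_p$.

Since $U/\Phi$ is free, $V=a^{-1}(p\mathbb Z_p)$ for a surjection $a:U/\Phi\to\mathbb Z_p$. The corestriction $H^1(V/\Phi,\mathbb Z_p)\to H^1(U/\Phi,\mathbb Z_p)$ is surjective mod $p$, because the cohomological dimension is at most one. By $p$-completeness it is surjective. So $\phi=\operatorname{cor}\psi$ for some $\psi$.

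Then $\phi|_V=\sum_{\sigma\in U/V}\sigma\psi$. Hence the class $[\phi]-\operatorname{tr}[\psi]\in\pi_1\mathsf L\hat A(U)$ restricts to zero on $V$. By Lemma 7.1 there is $w$ with
$$[\phi]=\operatorname{tr}\big([\psi]+[a']w\big).$$
The projection formula now gives
$$[\phi]\,y=\operatorname{tr}\big(([\psi]+[a']w)\,y|_V\big)=0 .$$
This proves the claim.

By the claim and Lemma 7.1, restriction $\pi_*M(U)\to\pi_*M(V)$ is injective whenever $[U:V]=p$. But every class vanishes after finitely many such restrictions. Therefore $M(G)=0$.

So $\alpha_F$ is a $K(1)$-local equivalence, and $\pi_*(T(F)/p^r)$ is $\beta$-power torsion. By (Q2), $K_*(F;\mathbb Z/p^r)$ has no $\beta$-torsion. The $\kappa$-linear splitting of §4 completes the proof. ∎

## 8. Proof of Theorem C

**Green functors.** Let $G=G_F$. Let $\mathbf A$ be the spectral Green functor $U\mapsto A(U)$ in the sense of [B]. Let $\mathbf H$ be the Eilenberg–Mac Lane object of the constant Green functor $\underline{\mathbb F}_p$. The Green functor completion of a connective $\mathbf A$-module $\mathbf M$ is
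$$\operatorname{Tot}\big(\mathbf H^{\otimes_{\mathbf A}(\bullet+1)}\otimes_{\mathbf A}\mathbf M\big).$$

Put $\mathbf M'=\hat A(G)\otimes_{A(G)}\mathbf M$, which is computed levelwise. Proposition 3.2(a) gives $\mathbf H'=\mathbf H$. So $\mathbf M\to\mathbf M'$ is an equivalence after $\mathbf H\otimes_{\mathbf A}-$, and hence after completion.

By Lemma 3.1, $\pi_0(\mathbf A')/p=\underline{\mathbb F}_p$. Each homotopy Mackey functor of $\mathbf M'/p$ is therefore an extension of two $\underline{\mathbb F}_p$-modules. So the Postnikov truncations of $\mathbf M'/p$ are finite extensions of $\mathbf H$-modules, and are complete. Completion lowers connectivity by at most one, since it is the limit of a tower of connectivity-preserving functors. It follows that $\mathbf M'/p$ is complete.

The completion of $\mathbf M$ is thus $(\mathbf M')_p$. By Proposition 3.2, its value at $U$ is $\mathbf M(U)^\wedge$. Hence the Green functor assembly map has value $\alpha_E$ at $U=G_E$. If $G$ has abelian Sylow $p$-subgroups, so do its open subgroups. Theorem A now gives the assertion.

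**Milnor K-theory.** By (Q1) and Proposition 3.2(a), the derived completion of the discrete ring $R(G)=K_0(\operatorname{Rep}G)$ along $R(G)\to\mathbb F_p$ is $\hat A(G)/\beta$. The classes of §6 remain independent modulo $(p,\beta)$. So $\pi_n(R(G_F)^\wedge)/p$ is infinite for all $n\ge1$ whenever the Sylow $p$-subgroups are non-abelian.

This applies to $F=\mathbb C(t)$. For that field $K_n^M(F)/p=0$ when $n\ge2$, so $\pi_n(R(G_F)^\wedge)$ is not the $p$-completion of $K^M_n(F)$. ∎
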